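\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\rk}{rk}

\title{Shellings of bounded complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

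\begin{document}

\begin{abstract}
  We study when the bounded cells of an affine hyperplane arrangement form a ball, and when that ball is shellable.
  Deforming a line shelling of an unbounded polyhedron yields a shelling of the bounded complex of every real arrangement without parallelism.
  This proves a conjecture of Zaslavsky from 1975.
  For arbitrary affine oriented matroids, collapsing in a dual complex shows that a single local obstruction decides whether the bounded complex is a ball, and two conjectures of Dong follow.
  Finally, we answer a question of Dong by showing that the bounded complex of a uniform affine oriented matroid need not be shellable.
\end{abstract}

\maketitle

\section{Introduction}
The bounded cells of an arrangement of affine hyperplanes in $\RR^d$ form a polytopal complex, the \emph{bounded complex}.
It is always pure \cite{Zas75}, contractible \cite{Zie88} and even collapsible \cite{Don06}.
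Yet it need not be a ball: the four lines $x=\pm1$ and $y=\pm x$ bound two triangles with just one point in common.
Zaslavsky \cite{Zas75} conjectured that the bounded complex is a ball for hyperplanes in general position and, more generally, whenever there is no parallelism among the hyperplanes and their intersections; cf.\ \cite[\S5]{Don08}.
Dong \cite{Don08} proved the first statement, in the setting of uniform affine oriented matroids.
He conjectured that the second one extends to oriented matroids as well, and that simplicial oriented matroids also give balls; the latter is a question from \cite{BLSWZ99}.
Further, he asked which affine oriented matroids have a ball as their bounded complex, and whether that complex is shellable in the uniform case.
Here we settle the second conjecture of Zaslavsky and these four problems of Dong.

Our starting point is an idea of Balla, Joswig and Weis \cite{BJW25}.
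They shell a polyhedral decomposition of $\RR^d$ by lifting it to an unbounded polyhedron, its dome, and by taking a line shelling of a truncation of that polyhedron.
Hyperplane arrangements have domes, and we would be done if the bounded regions came first in such a shelling.
However, for a vertical line each region is attached along those facets which are visible from one fixed point.
Then all initial segments are star-shaped, while bounded complexes need not be \cite[Ex 4.29]{BLSWZ99}.
We get around this by giving each region a viewpoint of its own, which solves a least squares problem.
The outcome is a one-parameter family of shellings of the truncated arrangement (Theorem~\ref{thm:family}).
At one end of the family lies the line shelling of the dome.
At the other end, if there is no parallelism, the bounded regions come first.
So Zaslavsky's conjecture holds, and the ball is shellable (Corollary~\ref{cor:zaslavsky}).
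To our knowledge, shellability is new even for hyperplanes in general position.

For oriented matroids there are no least squares problems, and we turn to a second device from \cite{BJW25}, which is to read an acyclic matching in the dual cell complex.
This leads to a complete criterion (Theorem~\ref{thm:ball}).
For a real arrangement with at least one bounded region it says that the bounded complex is a ball unless the star of some bounded cell is a cylinder, i.e., the sum of a polytope and a nonzero linear space.
In the example above the star of the origin is the strip $|x|\le 1$.
Both conjectures of Dong are consequences (Corollaries~\ref{cor:generic} and~\ref{cor:simplicial}).

The gap between the two methods is a real one.
In each dimension $d\ge 12$ there is a uniform affine oriented matroid whose bounded complex is a nonshellable ball (Theorem~\ref{thm:nonshellable}).

\subsection*{Related work}
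The strongest earlier result on Zaslavsky's second conjecture is due to Okazaki and Yanagawa \cite{OY18}.
They showed that the bounded complex is a contractible homology manifold if the element at infinity is in general position.
They obtained a ball in dimension two and for real arrangements in $\RR^3$.
Inspecting links by means of Newman's theorem is a strategy that we take from \cite{Don08}, although we do not use the results of that article.

For a generic linear form $\lambda$, the cones of a central arrangement which lie in the half-space $\lambda\ge0$ correspond to the bounded cells of an affine arrangement without parallelism.
Such complexes were shelled by Bj\"orner \cite{Bjo15} for the braid arrangement, and by Ehrenborg, Morel and Readdy \cite{EMR22} under a metric condition which holds for Coxeter arrangements.
Least squares solutions of linear inequalities were studied by Han \cite{Han80}.
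G\"artner and Schurr \cite{GS06} orient the edges of a cube by minimizing a strictly convex function; Lemma~\ref{lem:compare} is in a similar spirit.
Our nonshellable examples are built from Hall's oriented matroid with a mutation-free element \cite{Hal04}, which he used to show that cross-polytopes are not extendably shellable.

\subsection*{Structure}
Section~\ref{sec:real} deals with real arrangements and can be read on its own.
In Section~\ref{sec:cones} we construct acyclic matchings from cones in oriented matroids.
These are applied in Section~\ref{sec:balls} to characterize the bounded complexes which are balls.
Section~\ref{sec:nonshellable} contains the nonshellable examples, and Section~\ref{sec:parallels} explains what remains open.

\section{Shellings of hyperplane arrangements}\label{sec:real}

All cell complexes in this article are finite and regular.
We use shellability in the sense of Bj\"orner \cite{Bjo84}.

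\begin{definition}\label{def:shelling}
  Let $\sigma_1,\dots,\sigma_m$ be the maximal cells of a pure $d$-dimensional complex.
  For $d=0$ this ordering is always a \emph{shelling}.
  For $d\ge1$ it is a \emph{shelling} if $\partial\sigma_1$ has a shelling and, for each $j\ge2$, the set $\sigma_j\cap\bigcup_{k<j}\sigma_k$ is a nonempty union of facets of $\sigma_j$ which come first in some shelling of $\partial\sigma_j$.
\end{definition}

A shellable $d$-dimensional polytopal complex in $\RR^d$ is a ball \cite[Prop 4.3]{Bjo84}.
A facet of a $d$-polytope in $\RR^d$ is \emph{visible} from a point if that point violates the corresponding inequality.
Line shellings give the following; see also \cite[Thm 8.12]{Zie95}.

\begin{theorem}[Bruggesser--Mani \cite{BM71}]\label{thm:BM}
  Let $P\subset\RR^d$ be a $d$-polytope, and let $c$ be a point on none of its facet hyperplanes.
  Then $\partial P$ has a shelling in which the facets visible from $c$ come first.
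\end{theorem}

We fix an arrangement $\cA$ of distinct hyperplanes $H_1,\dots,H_n$ in $\RR^d$, where $d\ge1$ and $H_i$ is the zero set of $\ell_i(x)=\langle a_i,x\rangle-b_i$.
We assume that the normals $a_i$ span $\RR^d$, as otherwise no cell is bounded.
Cells are closed, and the $d$-dimensional ones are the \emph{regions}.
For a region $R$ we let $\ell_i^R$ be that one of the functions $\pm\ell_i$ which is nonnegative on $R$.

\subsection{Truncation and viewpoints}
The \emph{dome} of $\cA$ is the unbounded polyhedron
\[
  \Big\{(x,s)\in\RR^{d+1} \;\Big|\; s\le-\sum_{i=1}^n|\ell_i(x)|\Big\} \enspace .
\]
Its proper faces project to the cells of $\cA$.
In the language of \cite[\S3]{BJW25}, the arrangement is a normal complex, and the bounded complex is its tight span.
We cut the dome with the half-space $s\ge-t$.
The projection of the result is the polytope $\cB=\{x\mid\sum_i|\ell_i(x)|\le t\}$, and we take $t$ so large that all vertices of $\cA$ lie in the interior of $\cB$.
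The polytopes
\[
  R' \ = \ R\cap\cB \ = \ \Big\{x\in R\;\Big|\;\sum_{i=1}^n\ell_i^R(x)\le t\Big\}
\]
and their faces form the \emph{truncated arrangement} $\cA'$, whose combinatorial type does not depend on $t$.
If $R$ is bounded, then $R'=R$.
Otherwise $R'$ has one \emph{bounding facet}, in addition to the truncations of the facets of $R$.

Now we fix a number $\epsilon>0$ and a point $o\in\RR^d$.
Writing $u_+=\max(u,0)$, we associate with each region $R$ the function
\[
  f_R(x) \ = \ \epsilon\,\|x-o\|^2+\sum_{i=1}^n \big(\ell_i^R(x)_+\big)^2 \enspace .
\]
Note that the sum penalizes those inequalities of $R$ which $x$ \emph{satisfies}.
The function $f_R$ is differentiable and strictly convex, and it tends to infinity with $\|x\|$.

\begin{definition}
  The \emph{viewpoint} $c_R$ is the unique minimizer of $f_R$, and the \emph{height} of $R$ is $\phi(R)=f_R(c_R)$.
\end{definition}

For $J\subseteq[n]$ the quadratic function $q_J(x)=\epsilon\|x-o\|^2+\sum_{i\in J}\ell_i(x)^2$ has the minimizer
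\[
  c_J \ = \ \Big(\epsilon I+\sum_{i\in J}a_ia_i^{\top}\Big)^{-1}\Big(\epsilon\, o+\sum_{i\in J}b_ia_i\Big) \enspace .
\]
We call $o$ \emph{generic} if none of the points $c_J$ lies on a hyperplane of $\cA$.
Each map $o\mapsto c_J$ is an affine isomorphism, so for given $\epsilon$ this excludes only finitely many hyperplanes.
For $J=\{i\mid\ell_i^R(c_R)>0\}$ the gradients of $f_R$ and $q_J$ agree at $c_R$, whence $c_R=c_J$.
Thus, if $o$ is generic, no viewpoint lies on a hyperplane of $\cA$.

\begin{lemma}\label{lem:compare}
  Let $o$ be generic.
  Let $R$ and $Q$ be distinct regions, and let $S$ be the set of indices of the hyperplanes which separate them.
  \begin{enumerate}[a.]
  \item If $\ell_i^R(c_R)>0$ for all $i\in S$, then $\phi(Q)<\phi(R)$.
  \item If $\ell_i^R(c_R)<0$ for all $i\in S$, then $\phi(Q)>\phi(R)$.
  \item At most one region contains its own viewpoint.
  \end{enumerate}
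\end{lemma}

\begin{proof}
  We have $\ell_i^Q=-\ell_i^R$ for $i\in S$ and $\ell_i^Q=\ell_i^R$ otherwise.
  Omitting the terms with $i\in S$ from $f_R$ or from $f_Q$ therefore gives the same strictly convex function, $h$.

  In the first case $\phi(Q)\le f_Q(c_R)=h(c_R)<f_R(c_R)$.
  In the second case $h$ agrees with $f_R$ near $c_R$.
  Hence $c_R$ is a local minimizer of $h$, and so it is the unique global one, with value $\phi(R)$.
  For $x\ne c_R$ we get $f_Q(x)\ge h(x)>\phi(R)$.
  Moreover, $f_Q(c_R)>h(c_R)=\phi(R)$, and this proves b.

  Finally, $c_R\in R$ implies $c_R=c_{[n]}$, and that point lies in only one region.
\end{proof}

\begin{theorem}\label{thm:family}
  Let $\epsilon>0$, and let $o$ be generic.
  Then every ordering of the regions by weakly decreasing height is a shelling of $\cA'$.
  Each truncated region meets the union of its predecessors precisely in the facets which are visible from its viewpoint.
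\end{theorem}

\begin{proof}
  Increasing $t$, we may assume that all viewpoints lie in the interior of $\cB$.
  Consider a region $R$, and put $c=c_R$.
  Since $\sum_i\ell_i^R(c)\le\sum_i|\ell_i(c)|<t$, the point $c$ lies on no facet hyperplane of $R'$, and the bounding facet, if there is one, is not visible from $c$.

  So a visible facet of $R'$ lies in a hyperplane $H_i$ with $\ell_i^R(c)<0$.
  The region on the other side of that facet is separated from $R$ by $H_i$ only.
  It precedes $R$ by Lemma~\ref{lem:compare}b.

  Conversely, let $x\in R'\cap Q'$, where $Q$ precedes $R$.
  By Lemma~\ref{lem:compare}a there is a hyperplane $H_i$ separating $R$ from $Q$ with $\ell_i^R(c)<0$.
  As $\ell_i(x)=0$, the point $x+\delta(c-x)$ lies outside $R$ for every $\delta>0$.
  Consequently, $c$ violates some facet inequality of $R$ which is tight at $x$.
  That is, $x$ lies in a visible facet of $R'$.
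  This proves the second claim.

  In particular, the first region has no visible facet, so it contains its viewpoint.
  By Lemma~\ref{lem:compare}c every other region has at least one visible facet.
  Now Theorem~\ref{thm:BM} provides the shellings of the boundaries which Definition~\ref{def:shelling} asks for.
\end{proof}

\begin{remark}\label{rem:limit}
  Suppose that $o$ lies on no hyperplane of $\cA$, and let $\epsilon\to\infty$.
  Then all viewpoints tend to $o$, and $\phi(R)$ tends to
  \[
    \frac12\sum_{i=1}^n\ell_i(o)^2+\frac12\sum_{i=1}^n|\ell_i(o)|\,\ell_i^R(o) \enspace .
  \]
  Consider the dome of the rescaled functions $|\ell_i(o)|\,\ell_i$.
  Sorting the regions by decreasing limit height gives the order in which the vertical line over $o$, oriented upward, meets the facet hyperplanes of that dome.
  So Theorem~\ref{thm:family} deforms a line shelling from \cite[\S3]{BJW25}.
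\end{remark}

\subsection{Arrangements without parallelism}
We now look at the other limit, $\epsilon\to0$.
A region $R$ is \emph{thin} if its recession cone $\rec(R)$ has dimension less than $d$.
In that case there is no direction along which all the functions $\ell_i^R$ increase strictly.
By Gordan's theorem there are $y_1,\dots,y_n\ge0$ with sum one such that
\begin{equation}\label{eq:gordan}
  \sum_{i=1}^n y_i\,\ell_i^R(x) \ = \ \gamma_R \qquad\text{for all } x\in\RR^d \enspace ,
\end{equation}
for some constant $\gamma_R$.
Evaluating at an interior point of $R$ shows that $\gamma_R>0$.

\begin{proposition}\label{prop:thin}
  Suppose that the hyperplanes of $\cA$ have no common point.
  Then the thin regions form a nonempty initial segment in a shelling of $\cA'$.
\end{proposition}

\begin{proof}
  If $R$ is thin, then \eqref{eq:gordan} gives $\max_i\ell_i^R(x)\ge\gamma_R$ for all $x$.
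  Hence $\phi(R)\ge\gamma_R^2$, regardless of $\epsilon$ and $o$.
  The first region in Theorem~\ref{thm:family} contains its viewpoint.
  So its height is at least $\min_x\sum_i\ell_i(x)^2$, which is positive by assumption.
  Let $\delta>0$ be the least of these finitely many lower bounds.

  If $R$ is not thin, we pick $v$ in the interior of $\rec(R)$.
  For large $\lambda$ all the functions $\ell_i^R$ are negative at the point $x_R=-\lambda v$, and thus $\phi(R)\le\epsilon\|x_R-o\|^2$.
  We choose $\epsilon$ such that $\epsilon(\|x_R\|+1)^2<\delta$ for all these regions, and then we choose a generic point $o$ in the unit ball.
  Now the thin regions are exactly those of height at least $\delta$, and the first region is among them.
\end{proof}

We say that $\cA$ is \emph{without parallelism} if every intersection of hyperplanes which has positive dimension meets every hyperplane of $\cA$.
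Equivalently, whenever some of the hyperplanes have no common point, their normals span $\RR^d$.
Any number of hyperplanes may pass through a vertex.

\begin{corollary}\label{cor:zaslavsky}
  The bounded complex of an arrangement in $\RR^d$ without parallelism is a point or a shellable $d$-ball.
\end{corollary}

\begin{proof}
  If all hyperplanes share a point, then that point is the only bounded cell.
  Otherwise Proposition~\ref{prop:thin} applies.
  Let $R$ be thin, and let $J$ be the support of $y$ in \eqref{eq:gordan}.
  Since $\gamma_R\ne0$, the hyperplanes indexed by $J$ have no common point, and so their normals span $\RR^d$.
  Along a vector $v\in\rec(R)$ none of the functions $\ell_i^R$ decreases.
  Hence \eqref{eq:gordan} forces $\langle a_i,v\rangle=0$ for all $i\in J$, and we get $v=0$.
  Therefore the thin regions are the bounded ones.
  As the bounded complex is pure \cite{Zas75,Don06}, it consists of these regions and their faces.
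\end{proof}

\begin{example}
  The functions $x$, $y$, $x+2y-6$ and $2x+y-6$ define four lines in general position.
  They bound the quadrangle with vertices $(0,0)$, $(3,0)$, $(2,2)$, $(0,3)$ as well as two triangles, which share only the point $(2,2)$.
  For $\epsilon\to0$ the viewpoint of the quadrangle tends to its interior point $(\frac95,\frac95)$, and the height tends to $\frac{36}{5}$.
  The viewpoint of the triangle with vertices $(3,0)$, $(6,0)$, $(2,2)$ tends to $(1,2)$, and the height tends to $6$.
  From there only the edge shared with the quadrangle is visible.
  The other triangle is symmetric.
\end{example}

\section{Cones in oriented matroids}\label{sec:cones}

Our reference for oriented matroids is \cite{BLSWZ99}.
Let $\cM$ be a loopless oriented matroid of rank $d+1$ on the set $E$, with covectors $\cL\subseteq\{+,-,0\}^E$.
We order sign vectors componentwise, with $0$ below $+$ and $-$, and $\rk$ is the rank function of the poset $\cL$.
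The zero set of $X$ is $z(X)$.
Two sign vectors \emph{conform} if they have no opposite nonzero entries.
Covectors are closed under negation and under the composition $X\circ Y$, and they admit \emph{elimination}: if $X_e=-Y_e\ne0$, then some covector vanishes at $e$ and agrees with $X\circ Y$ wherever $X$ and $Y$ do not have opposite nonzero entries.
For $F\subseteq E$ the restrictions of the covectors to $F$ are the covectors $\cL|_F$ of an oriented matroid on $F$.

The order complex of a poset $P$ is written $\Delta(P)$, and PL stands for piecewise linear.
We rely on two standard facts.
\begin{enumerate}[(F1)]
\item For $X<Y$ in $\cL$ the open interval $(X,Y)$ is the face poset of a regular cell decomposition of a PL sphere of dimension $\rk Y-\rk X-2$.
  The same holds for $\cL_{>X}$, with dimension $d-\rk X$; see \cite[Cor 4.3.7, Prop 4.7.26]{BLSWZ99}.
\item If the underlying matroid is connected, then for each $g\in E$ there is a tope all of whose nonzero faces are positive at $g$.
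  Indeed, the number of such topes is the beta invariant \cite[\S4.6]{BLSWZ99}, which is positive for connected matroids \cite{Cra67}.
\end{enumerate}

A matching in the Hasse diagram of a finite poset is \emph{acyclic} in the sense of Chari \cite{Cha00} if and only if there is a linear extension in which matched elements are consecutive \cite[Thm 11.2]{Koz08}.
We will work with the latter description.
Note that two comparable elements which are consecutive in a linear extension necessarily form a cover relation.
Unmatched elements are \emph{critical}.

\begin{definition}
  Let $G\subseteq E$ and $s\in\{+,-,0\}^G$.
  The set $K=\{Z\in\cL\mid Z|_G\le s\}$ is a \emph{cone} defined on $G$.
  For $F\subseteq E$ we let
  \[
    U(F) \ = \ \{Y\in\cL|_F \mid Z|_F\le Y \text{ for some nonzero } Z\in K\} \enspace ,
  \]
  and we call such a covector $Z$ a \emph{witness} for $Y$.
\end{definition}

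For a real linear arrangement, $U(F)$ lists the closed cells of the subarrangement $F$ which meet the cone outside the origin.
It is an order filter in $\cL|_F$.
The matching below is built one element at a time, much like the collapses of ample classes in \cite{CCMW22}.

\begin{proposition}\label{prop:cone}
  Let $K$ be a cone defined on $G$, and suppose that $F\cup G=E$.
  \begin{enumerate}[a.]
  \item If $K=-K$, then $U(F)$ has an even number of elements.
  \item If $K\ne-K$, then $U(F)$ has an acyclic matching with exactly one critical element.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The set $W=K\cap-K$ consists of the covectors which vanish on $G$.
  Let $F_0\subseteq E\setminus G\subseteq F$ be a basis of the contraction $\cM/G$.
  Then every sign vector on $F_0$ is the restriction of an element of $W$, and no nonzero covector vanishes on $F_0\cup G$.
  If $K=-K$, then $K=W$, and so $U(F_0)$ consists of the $3^{|F_0|}-1$ nonzero sign vectors on $F_0$.

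  If $K\ne-K$, we pick $Z\in K\setminus W$ with as few nonzero entries in $F_0$ as possible.
  Suppose that $Z_e\ne0$ for some $e\in F_0$.
  There is an element of $W$ which equals $-Z_e$ at $e$ and vanishes on the rest of $F_0$.
  Eliminating $e$ yields a covector which vanishes at $e$ and agrees with $Z$ on the rest of $F_0\cup G$, contrary to our choice.
  Hence $Z|_{F_0}=0$, and therefore
  \begin{equation}\label{eq:cube}
    U(D) \ = \ \{+,-,0\}^D \qquad\text{for all } D\subseteq F_0 \enspace .
  \end{equation}

  Next, for an arbitrary cone $K$, let $F_0\subseteq D\subsetneq F$ and $e\in F\setminus D$.
  We claim that the restriction map $\pi\colon U(D\cup e)\to U(D)$ has the following property.
  \begin{enumerate}
  \item[$(*)$] The fiber over each $Y\in U(D)$ is either a single element or the \emph{triple} formed by $(Y,0)$, $(Y,+)$ and $(Y,-)$.
  \end{enumerate}
  Composing a witness for $Y$ with any covector that extends $Y$ shows that the fiber is not empty.
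  If it contains $(Y,0)$ and $(Y,\sigma)$ with $\sigma\ne0$, then it also contains $(Y,0)\circ(-Y,-\sigma)=(Y,-\sigma)$, because $U(D\cup e)$ is a filter.
  It remains to consider a fiber which contains $(Y,+)$ and $(Y,-)$, with witnesses $Z$ and $Z'$.
  By elimination $(Y,0)$ lies in $\cL|_{D\cup e}$.
  If $Z$ or $Z'$ vanishes at $e$, it is a witness for $(Y,0)$.
  Otherwise $Z_e=+$ and $Z'_e=-$, while $Z$ and $Z'$ conform on $D\cup G$.
  Eliminating $e$ gives a covector $Z''$ which agrees with $Z\circ Z'$ on $D\cup G$.
  So $Z''$ lies in $K$, and it is nonzero as $Z$ does not vanish on $F_0\cup G$.
  Thus $Z''$ is a witness for $(Y,0)$, which proves $(*)$.

  By $(*)$ the sets $U(F_0)$ and $U(F)$ have the same parity, and this settles a.
  For b we start with the one-element poset $U(\emptyset)$ and add the elements of $F$ one by one, those of $F_0$ first.
  In view of \eqref{eq:cube}, property $(*)$ holds in every step.
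  So it suffices to lift an acyclic matching with one critical element along a map $\pi$ which satisfies $(*)$.

  Let $Y<Y'$ be a matched pair in $U(D)$.
  If $(Y,\sigma)$ and $(Y',\tau)$ lie in $U(D\cup e)$, then so does their composition, which lies above $(Y,\sigma)$ and belongs to the fiber over $Y'$.
  Hence, if both fibers are single elements, these are comparable.
  Further, if the fiber over $Y$ is a triple, then so is the fiber over $Y'$.

  Now suppose that the fiber over $Y$ is a single element $(Y,\sigma)$, while the fiber over $Y'$ is a triple.
  We show that $\sigma\ne0$.
  Otherwise $(Y,0)<(Y',0)<(Y',+)$ is a chain, so the matroid rank of $z(Y)\cup e$ exceeds that of $z(Y')$ by at least two.
  Since $Y'$ covers $Y$, the ranks of $z(Y)$ and $z(Y')$ differ by one.
  Thus $e$ is not spanned by $z(Y)$, and some element of $\cL|_{D\cup e}$ vanishes on $z(Y)$ but not at $e$.
  Composing $(Y,0)$ with it produces a second element in the fiber over $Y$, a contradiction.

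  Take a linear extension of $U(D)$ in which matched elements are consecutive.
  We replace each matched pair, and also the critical element, by its preimage.
  Depending on the sizes of the fibers, we list that preimage as follows, where brackets indicate the new matched pairs.
  \[
    \begin{array}{ll}
      \text{critical, size } 1\colon & (Y,\sigma) \\[2pt]
      \text{critical, size } 3\colon & [(Y,0),(Y,-)],\ (Y,+) \\[2pt]
      \text{pair, sizes } 1,1\colon & [(Y,\sigma),(Y',\tau)] \\[2pt]
      \text{pair, sizes } 1,3\colon & [(Y',0),(Y',-\sigma)],\ [(Y,\sigma),(Y',\sigma)] \\[2pt]
      \text{pair, sizes } 3,3\colon & [(Y,0),(Y',0)],\ [(Y,+),(Y',+)],\ [(Y,-),(Y',-)]
    \end{array}
  \]
  Each row is a linear extension of the respective preimage; for the fourth row this uses $\sigma\ne0$.
  As $\pi$ preserves the order, we obtain a linear extension of $U(D\cup e)$.
  Matched elements are comparable and consecutive, and exactly one element is critical.
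\end{proof}

\section{Bounded complexes which are balls}\label{sec:balls}

An \emph{affine oriented matroid} is a pair $(\cM,g)$ with $g\in E$.
Its \emph{bounded complex} is the regular cell complex with face poset
\[
  \Gamma \ = \ \{X\in\cL\setminus\{0\}\mid Z_g=+ \text{ for all covectors } Z \text{ with } 0<Z\le X\} \enspace .
\]
For a real arrangement, $g$ is the hyperplane at infinity.
If $\cM=\cM_1\oplus\cM_2$ with $g$ in the first summand, then each covector $(X_1,X_2)$ lies above $(0,X_2)$.
So $\Gamma$ is also the bounded complex of $(\cM_1,g)$.
Hence we may always replace $\cM$ by the connected component of $g$.
For connected $\cM$ we have $\dim\Gamma=d$ by (F2).

For $X\in\Gamma\cup\{0\}$ we set
\begin{gather*}
  \Gamma_X \ = \ \{Y\in\Gamma\mid Y>X\} \,, \qquad U_X \ = \ \cL_{>X}\setminus\Gamma_X \,, \\
  K_X \ = \ \{Z\in\cL\mid Z_g\ne+ \text{, and $Z$ and $X$ conform}\} \enspace .
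\end{gather*}
Then $K_X$ is a cone defined on $\supp(X)\cup g$.
For $X\in\Gamma$ all its elements vanish at $g$.
For $X=0$ we have $\Gamma_0=\Gamma$, and $K_0\ne-K_0$ because $g$ is not a loop.

\begin{definition}
  A cell $X\in\Gamma$ is \emph{cylindrical} if $K_X=-K_X\ne\{0\}$.
  Equivalently, $K_X\ne\{0\}$, and each element of $K_X$ vanishes on $\supp(X)$.
\end{definition}

\begin{remark}
  In a real arrangement the union of the regions which contain a cell $X$ is a convex polyhedron, the \emph{star} of $X$.
  It is cut out by those hyperplanes which do not contain $X$, and $K_X$ is the set of sign vectors of its recession cone.
  So a bounded cell is cylindrical if and only if its star is the sum of a polytope and a nonzero linear space.
\end{remark}

\begin{lemma}\label{lem:unbounded}
  Let $X\in\Gamma\cup\{0\}$.
  The set $U_X$ is empty if and only if $K_X=\{0\}$.
  If $K_X=-K_X$, then $U_X$ has an even number of elements.
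  Otherwise the polyhedron $\Delta(U_X)$ is PL collapsible.
\end{lemma}

\begin{proof}
  Restriction to $F=z(X)$ is an isomorphism from $\cL_{\ge X}$ to $\cL|_F$.
  A covector $Y\ge X$ lies in $U_X$ if and only if it has a nonzero face $Z$ with $Z_g\ne+$.
  These faces are exactly the nonzero elements of $K_X$ with $Z|_F\le Y|_F$.
  So $U_X$ is isomorphic to the poset $U(F)$ of the cone $K_X$.
  This gives the first claim, and the second one is Proposition~\ref{prop:cone}a.

  By (F1) the complexes $\Delta(\cL_{\ge Y})$, for $Y>X$, are PL balls.
  They are the cells of the dual decomposition of the sphere $\Delta(\cL_{>X})$.
  Since $U_X$ is a filter, the dual cells of its elements form a subcomplex, whose underlying space is $\Delta(U_X)$.
  Reversing the order, Proposition~\ref{prop:cone}b yields an acyclic matching on that subcomplex with a single critical cell.
  So the subcomplex collapses to a vertex \cite[Thm 11.13]{Koz08}.
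  The collapses are PL because all cells are PL balls.
\end{proof}

To get from $U_X$ to its complement we use regular neighborhoods; see \cite[Chap 3]{RS72}.

\begin{lemma}\label{lem:complement}
  Let $A$ and $B$ be the subcomplexes of a simplicial PL $m$-sphere which are induced on complementary sets of vertices.
  If $A$ is a PL $m$-manifold, possibly with boundary, and $B$ is PL collapsible, then $A$ is a PL $m$-ball.
\end{lemma}

\begin{proof}
  This is clear for $m=0$, so let $m\ge1$.
  Let $p$ be the simplicial map from the sphere to $[0,1]$ which sends $A$ to $0$ and $B$ to $1$.
  Then $N_A=p^{-1}[0,\frac12]$ and $N_B=p^{-1}[\frac12,1]$ are regular neighborhoods of $A$ and $B$.
  As $B$ is collapsible, $N_B$ is a PL ball \cite[Cor 3.27]{RS72}.
  The closure of its complement is $N_A$, and this is a PL ball by Newman's theorem \cite[Cor 3.13]{RS72}.

  The closure of the complement of $A$ is a PL manifold with boundary $\partial A$ \cite[Cor 3.14]{RS72}.
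  Adding a collar of that boundary to $A$ gives a regular neighborhood of $A$ \cite[Cor 3.30]{RS72}, which is PL homeomorphic to $A$.
  By the uniqueness of regular neighborhoods it is also PL homeomorphic to $N_A$.
\end{proof}

Recall that a $d$-dimensional simplicial complex is \emph{Cohen--Macaulay} over a field if the link of each face with $k\ge0$ vertices has no reduced homology in degrees below $d-k$.
This is a topological property \cite{Mun84}, and balls have it.
Our main result on oriented matroids reads as follows.

\begin{theorem}\label{thm:ball}
  Let $(\cM,g)$ be an affine oriented matroid, where $\cM$ is connected of rank $d+1$.
  The following statements are equivalent.
  \begin{enumerate}[i)]
  \item The bounded complex $\Gamma$ is a PL $d$-ball.
  \item The bounded complex is homeomorphic to a ball.
  \item The complex $\Delta(\Gamma)$ is Cohen--Macaulay over some field.
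  \item No cell of $\Gamma$ is cylindrical.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We already know that i) implies ii) and that ii) implies iii).
  For $X\in\Gamma\cup\{0\}$ we write $m=d-\rk X$ for the dimension of the sphere $\cL_{>X}$.

  Suppose that $X$ is cylindrical.
  By Lemma~\ref{lem:unbounded} the set $U_X$ is nonempty and of even size.
  The size of $\cL_{>X}$ is even, too, since the nonzero elements of $\cL|_{z(X)}$ come in opposite pairs.
  Hence $\Gamma_X$ is a proper subcomplex, possibly empty, of a cellular $m$-sphere, and it has an even number of cells.
  So its reduced Euler characteristic is odd, while its reduced homology vanishes in degree $m$.
  Consequently, over any field, it has reduced homology in a degree below $m$.
  Now $\Delta(\Gamma_X)$ is the link in $\Delta(\Gamma)$ of a maximal chain in $(0,X]$, which has $\rk X$ elements.
  As $\dim\Gamma=d$, statement iii) fails.
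  Thus iii) implies iv).

  Finally, assume iv).
  By descending induction on the rank of $X\in\Gamma\cup\{0\}$ we show that $\Delta(\Gamma_X)$ is a PL $m$-sphere if $K_X=\{0\}$, and a PL $m$-ball otherwise.
  In the first case $\Gamma_X=\cL_{>X}$, and we are done by (F1).
  In the second case $K_X\ne-K_X$, so $\Delta(U_X)$ is collapsible by Lemma~\ref{lem:unbounded}.
  In particular, $m\ge0$, and $\Gamma_X$ is not empty.
  The link of a vertex $Y$ in $\Delta(\Gamma_X)$ is the join of $\Delta((X,Y))$ and $\Delta(\Gamma_Y)$.
  By (F1) and by induction this is a PL sphere or a PL ball of dimension
  \[
    (\rk Y-\rk X-2)+(d-\rk Y)+1 \ = \ m-1 \enspace .
  \]
  Hence $\Delta(\Gamma_X)$ is a PL $m$-manifold, and it is a ball by Lemma~\ref{lem:complement}.
  For $X=0$ we obtain i).
\end{proof}

\subsection*{Two conjectures of Dong}
The element $g$ is in \emph{general position} if every circuit through $g$ is spanning.
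For real arrangements this means that there is no parallelism.
The condition holds if $\cM/g$ is uniform, since then each circuit through $g$ has $d+2$ elements.
So the next result proves \cite[Conj 5.1]{Don08}, and it shows that the bounded complexes which \cite{OY18} recognizes as homology manifolds are balls.

\begin{corollary}\label{cor:generic}
  If $g$ is in general position, then the bounded complex of $(\cM,g)$ is a PL ball.
\end{corollary}

\begin{proof}
  If $g$ is a coloop, then $\Gamma$ is a point.
  Otherwise $\cM$ has a spanning circuit, and so it is connected.
  Suppose that $X$ is cylindrical, and let $G=\supp(X)$.
  Some nonzero covector vanishes on $G$, so $G$ is not spanning and contains no circuit through $g$.
  Thus there is a covector $Z$ with $Z_g=-$ which vanishes on $G\setminus g$.
  Eliminating $g$ from $X$ and $Z$ yields an element of $K_X$ which agrees with $X$ on $G\setminus g$.
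  That element vanishes on $G$, and so $G=\{g\}$.
  Then $g$ is a coloop, a contradiction.
  The claim now follows from Theorem~\ref{thm:ball}.
\end{proof}

An oriented matroid is \emph{simplicial} if each interval $[0,X]$ in $\cL$ is a Boolean lattice.
This property passes to the contraction of any flat, whose covectors form an order ideal in $\cL$.
For real arrangements the following lemma is known \cite{CM19}.

\begin{lemma}\label{lem:simplicial}
  If $\cM$ is simplicial and connected, then $\cM/F$ is connected for every flat $F\ne E$.
\end{lemma}

\begin{proof}
  By induction it suffices to treat the case where $F$ is the closure of one element $e$, and $d\ge1$.
  By (F2) there is a tope $T$ whose vertices, i.e., the cocircuits below $T$, are all positive at $e$.
  As $\cM$ is simplicial, there are exactly $d+1$ of them, say $V_0,\dots,V_d$.
  We pick an element $b_i$ in the zero set of the facet of $T$ opposite to $V_i$.
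  Then $V_j$ vanishes at $b_i$ if and only if $i\ne j$.
  So $B=\{b_0,\dots,b_d\}$ is a basis, and $e$ is not spanned by any of the sets $B\setminus b_i$.
  Therefore $B\cup e$ is a circuit with $d+2$ elements.
  It follows that $B$ is a spanning circuit of the loopless matroid $\cM/F$, which is thus connected.
\end{proof}

We arrive at \cite[Conj 5.2]{Don08}.

\begin{corollary}\label{cor:simplicial}
  The bounded complex of a simplicial affine oriented matroid is a PL ball.
\end{corollary}

\begin{proof}
  The component of $g$ arises by contracting a flat, so we may assume that $\cM$ is connected.
  Suppose that $X$ is cylindrical.
  We pick a cocircuit $V\le X$ and a cocircuit $V'$ below a nonzero element of $K_X$.
  Their supports are disjoint.
  Hence $V\circ V'$ is the join of two atoms in a Boolean lattice, and so it has rank two.
  Contracting its zero set gives a loopless matroid of rank two whose ground set is the disjoint union of two cocircuits.
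  Such a matroid has just two parallel classes and is disconnected.
  This contradicts Lemma~\ref{lem:simplicial}, and so Theorem~\ref{thm:ball} applies.
\end{proof}

\section{Nonshellable bounded complexes}\label{sec:nonshellable}

By Corollary~\ref{cor:zaslavsky} the bounded complex of a realizable uniform affine oriented matroid is shellable.
We will now see that realizability cannot be dropped.

For a tope $T$ of a uniform oriented matroid, let $T^e$ arise by reversing the sign at $e$.
The element $e$ is a \emph{wall} of $T$ if $T^e$ is again a tope.
In rank four each tope has at least four walls, and an element is \emph{mutation-free} if it is not a wall of any tope with exactly four walls.
The first example is due to Richter-Gebert \cite{RG93}, and Bokowski and Rohlfs \cite{BR01} found one with $17$ elements.
We use the following smaller one; see also \cite{CCMW22,KM23}.

\begin{theorem}[Hall \cite{Hal04}]\label{thm:hall}
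  There is a uniform oriented matroid of rank four on $13$ elements which has a mutation-free element.
\end{theorem}

Let $\cN$ be such an oriented matroid on $F\cup\{h\}$, where $|F|=12$ and $h$ is mutation-free.
We consider the set
\[
  C \ = \ \{T|_F\mid T \text{ is a tope of $\cN$ with } T_h=+\} \enspace .
\]
Each $T\in C$ gives the facet $\{(e,T_e)\mid e\in F\}$ of the cross-polytope with vertex set $F\times\{+,-\}$.
These facets generate a simplicial complex, $\Sigma$.
The next observation also goes back to Hall; cf.\ \cite[\S4]{CCMW22}.
We include the short proof.

\begin{lemma}\label{lem:hall}
  The complex $\Sigma$ is not shellable.
\end{lemma}

\begin{proof}
  Suppose that $T\in C$ comes last in a shelling.
  As $h$ is mutation-free, the tope $(T,+)$ has at least four walls other than $h$.
  So there is a set $S\subseteq F$ of size four with $T^e\in C$ for all $e\in S$.
  The link of the face $T|_{F\setminus S}$ is a subcomplex of the boundary of the four-dimensional cross-polytope.
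  It inherits a shelling \cite[Lem 8.7]{Zie95}, whose last facet $T|_S$ is attached along its entire boundary.
  Hence the link has homology in degree three, and so it is the whole $3$-sphere.
  This means that the topes of $\cN$ which are positive at $h$ show all $16$ sign patterns on $S$.
  One of them then agrees with a signed circuit on the five-element set $S\cup h$, which contradicts orthogonality.
\end{proof}

Our plan is to make $\Sigma$ appear as a vertex link in a bounded complex, via duality.
We need lexicographic extensions \cite[\S7.2]{BLSWZ99}.
Given a uniform oriented matroid of rank four, distinct elements $e_1,\dots,e_4$ and signs $\alpha_1,\dots,\alpha_4$, there is a uniform extension by an element $p=[e_1^{\alpha_1},\dots,e_4^{\alpha_4}]$ with the following property.
Each cocircuit $V$ extends to a cocircuit with $V_p=\alpha_iV_{e_i}$, where $i$ is the first index with $V_{e_i}\ne0$.
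By orthogonality there is a signed circuit which has the sign $\alpha_i$ at each $e_i$ and is negative at $p$.

\begin{theorem}\label{thm:nonshellable}
  For every $d\ge12$ there is a uniform affine oriented matroid of rank $d+1$ on $d+5$ elements whose bounded complex is not shellable.
\end{theorem}

\begin{proof}
  Fix three elements $f_1,f_2,f_3$ of $F$.
  We extend $\cN$ successively by $p_1$, $p_2$ and $p_3$, each of the form $[h^+,f_1^+,f_2^+,f_3^+]$, and then by $p_4=[h^+,p_1^-,p_2^-,p_3^-]$.
  After that we add $d-12$ further elements, each of the form $[p_1^+,p_2^+,p_3^+,p_4^+]$; they form a set $F'$.
  The result is a uniform oriented matroid $\widetilde\cN$ of rank four on $d+5$ elements.
  We put $P=\{p_1,p_2,p_3,p_4\}$.

  We claim that the topes of $\widetilde\cN$ which are positive on $P$ are the sign vectors which restrict to an element of $C$ on $F$ and are positive everywhere else.
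  For each $e\in F'\cup h$ there is a signed circuit which is positive on $P$ and negative at $e$.
  So a tope which is positive on $P$ is also positive on $F'\cup h$, and its restriction to $F$ lies in $C$.
  Conversely, let $T$ be a tope of $\cN$ with $T_h=+$.
  Some cocircuit $V\le T$ is positive at $h$, and it extends to a cocircuit of $\widetilde\cN$ which is positive at all new elements.
  Composing the latter with any covector that extends $T$ proves the claim.

  Now we reorient $h$, rename it $g$, and let $\cM$ be the dual of the resulting oriented matroid.
  Then $\cM$ is uniform of rank $d+1$, and its bounded complex $\Gamma$ is a $d$-ball by Corollary~\ref{cor:generic}.
  The sign vector $X$ which is positive on $P\cup g$ and zero elsewhere is a cocircuit of $\cM$, hence a vertex of $\Gamma$.
  Its zero set $F\cup F'$ is independent in $\cM$, so every sign vector above $X$ is a covector.
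  A tope $T\ge X$ belongs to $\Gamma$ if and only if no cocircuit $V\le T$ of $\cM$ vanishes at $g$.
  That is, no signed circuit of the deletion $\widetilde\cN\setminus h$ lies below $T|_{E\setminus g}$, which says that $T|_{E\setminus g}$ is a tope of $\widetilde\cN\setminus h$.
  By the claim, the maximal cells of $\Gamma$ which contain $X$ are the elements of $C$, extended by positive signs.

  Suppose that $\Gamma$ has a shelling, and consider the induced ordering of $C$.
  Let $T$ and $T'$ be maximal cells containing $X$, where $T'$ precedes $T$.
  They have a common face $Y$, obtained from $T$ by putting zeros where $T$ and $T'$ differ.
  By Definition~\ref{def:shelling}, the cell $Y$ lies in a facet of $T$ which belongs to an earlier maximal cell.
  That cell is $T^e$ for some $e\in z(Y)\subseteq F$, and it contains $X$.
  So, whenever $T'$ precedes $T$ in $C$, there is an element $e$ with $T'_e\ne T_e$ such that $T^e$ lies in $C$ and precedes $T$.
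  This is the condition for a shelling of the simplicial complex $\Sigma$, and it contradicts Lemma~\ref{lem:hall}.
\end{proof}

\begin{remark}
  Only the number $12$ depends on Hall's particular example.
  Any uniform oriented matroid of rank four on $k+1$ elements with a mutation-free element gives the same conclusion for all $d\ge k$.
\end{remark}

\section{About arrangements with parallels}\label{sec:parallels}

Theorem~\ref{thm:ball} decides for every real arrangement whether its bounded complex is a ball.
Our shellings reach less far.
In the presence of parallelism, Proposition~\ref{prop:thin} shells the thin regions, and some of these may be unbounded.
The limit heights do not always tell them from the bounded ones.

\begin{example}
  Consider the five lines given by $x+1$, $x-9$, $y$, $y-x$ and $x+y-2$.
  No cell is cylindrical, and the five bounded regions form a disk.
  The strip $-1\le x\le9$ contains two further regions, which are thin but unbounded.
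  For each region $R$ in the strip, the first two functions contribute at least $50$ to $f_R$, with equality on the line $x=4$.
  If $R$ is one of the two unbounded regions, or one of the two bounded regions with an edge on $x=-1$, then the other three terms of the sum vanish simultaneously at some point of that line.
  So the heights of these four regions all tend to $50$ as $\epsilon\to0$.
\end{example}

The disk in this example is shellable nevertheless, like every polygonal disk.
We do not know what happens in higher dimensions.

\begin{question}
  Is the bounded complex of a real hyperplane arrangement shellable whenever it is a ball?
\end{question}

\end{document}
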